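\documentclass{article}
\usepackage{amsmath,amssymb}

\newcounter{st}
\newenvironment{stat}[1]{\par\medskip\noindent\refstepcounter{st}%
 {\bf\thest. #1:}\ \it}{\par\medskip}
\newenvironment{rem}{\par\medskip\noindent\refstepcounter{st}%
 {\bf\thest.} {\it Remark}:\ }{\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\B}{\hfill$\Box$\par\medskip}
\newcommand{\ka}{{\sf k}}
\newcommand{\Zp}{{\mathbb Z}[1/p]}

\begin{document}
\title{Algebraic graphs of extremal girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over an algebraically closed field of any characteristic we classify the
bipartite graphs, given by algebraic equations, which have no cycle of length
less than $2n$, $n\ge3$, and whose dimensions attain the Moore bound. No group
action, smoothness or completeness is assumed. We find that $n=3$, $4$ or $6$
and that, up to birational and Frobenius maps, the graph is the incidence graph
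of the projective plane, the symplectic quadrangle or the split Cayley hexagon.
This gives the classification of complete algebraic generalized polygons in
positive characteristic and solves the uniqueness problem of Kronenthal and
Lazebnik for algebraically defined graphs of girth eight.
\end{abstract}

\paragraph{} Thick generalized $n$-gons exist for every $n\ge 3$, but finite
ones require $n\in\{3,4,6,8\}$ (see \cite{FH}) and compact connected ones of
finite dimension require $n\in\{3,4,6\}$ (see \cite{Knarr}, \cite{VM}). By
means of the topological theory, Kramer and Tent \cite{KT} proved that in
characteristic zero there are, up to duality, just three algebraic polygons.
Complex projective manifolds with two $\mathbb P^1$-fibrations lead to the same
list (see \cite{Wat}, \cite{OSWW}). For positive characteristic we know only of
partial results, such as those in \cite{Tent}.

A wider question comes from graph theory. A graph with $N$ vertices and no cycle
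of length at most $2\ell$ has $O(N^{1+1/\ell})$ edges. Erd\H os \cite{Erdos}
conjectured this to be sharp, and for $\ell=2,3,5$ the three polygons above show
that it is (see \cite{Benson}). Further examples have long been sought among
graphs defined by polynomial equations (see the survey \cite{LSW}). Already for
$\ell=3$ Kronenthal and Lazebnik \cite{KL} raised the problem whether, over an
algebraically closed field, the usual triangular systems of equations can give
anything but the classical graph. Special families of equations are treated in
\cite{KL}, \cite{KLW} and \cite{XCT}.

Our purpose is to determine all algebraic graphs, over an algebraically closed
field, whose dimensions are extremal for their girth. We show that birationally
there are only the three classical ones (Theorem \ref{main}). From this we
deduce the classification of complete algebraic polygons in every characteristic
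(Theorem \ref{polygons}) and the solution of the problem of Kronenthal and
Lazebnik (Theorem \ref{eight}). We also deduce that no algebraic graph reaches
the exponent $1+1/\ell$ for $\ell=4$ or $\ell\ge6$ (Theorems \ref{girth} and
\ref{C8}). The conjecture of Erd\H os itself is not decided here.

The method has a parallel in the classification of imprimitive algebraic groups by
Bartolone, Di Bartolo and Strambach \cite{BDS}. There, sharp transitivity forces
a commutator to be a monomial whose exponents are powers of the characteristic.
The exponents which occur satisfy linear relations, and they serve as the
invariants of the classification. Our proof has three analogous steps, with no group at
hand, the uniqueness of short walks taking the place of sharp transitivity. The
monomial law is Lemma \ref{pencil}, the linear relations are found in \S3, and
\S4 shows that two exponents determine the graph. The link between the steps is
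the identity (\ref{exchange}). For semisimple groups it is the determinantal
identity of Fomin and Zelevinsky \cite{FZ}, a form of the discrete Toda equation.
Our two exponents play the part of the Cartan integers, which in \cite{OSWW} are
obtained as intersection numbers.

Standard facts on generalized polygons may be found in \cite{VM}, and those on
varieties in \cite{Hart}.

\paragraph{\S1.} Let $\ka$ be an algebraically closed field of characteristic
exponent $p$, so that $p=1$ in characteristic zero. Varieties are irreducible. We
allow $p$-th roots of regular and rational functions. Thus orders of vanishing
lie in $\Zp$, and all function fields are replaced by their perfect closures. A
{\it birational equivalence} is an isomorphism of such fields. It gives a
homeomorphism between dense open sets, and every dominant, generically injective
morphism is one.

We may enlarge $\ka$: our hypotheses persist by the Nullstellensatz, and the maps
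we construct can be specialized. So we assume that $\ka$ has infinite
transcendence degree over an algebraically closed subfield $\ka_0$ over which the
data are defined. {\it Generic} means generic over $\ka_0$, unless another field
is named.

An {\it algebraic graph} $\Gamma=(X_0,X_1,Z)$ consists of two disjoint varieties
of vertices and a locally closed subvariety $Z\subset X_0\times X_1$ of edges
which dominates both factors. Types $i$ are read modulo $2$. We write $Z_v$ for
the set of neighbours of $v$ and put $d_i=\dim Z-\dim X_i$. Two algebraic graphs
are {\it birationally equivalent} if there are birational equivalences
$X_i\to X_i'$ taking generic edges to generic edges.

A {\it walk} of length $m$ and type $i$ is a sequence $v_0,\dots,v_m$ of
successively adjacent vertices with $v_0\in X_i$. It is {\it reduced} if
$v_{j-1}\ne v_{j+1}$ for all $j$. For $n\ge3$ we call $\Gamma$
{\it $n$-extremal} if
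\begin{itemize}
\item[1.] $d_0>0$ and $d_1>0$;
\item[2.] there is no cycle of length less than $2n$, that is, two vertices are
joined by at most one reduced walk of length at most $n-1$;
\item[3.] $\dim X_{i+n-1}=d_i+d_{i+1}+\dots+d_{i+n-2}$ for $i=0,1$.
\end{itemize}
The incidence graphs of the projective plane, the symplectic quadrangle and the
split Cayley hexagon over $\ka$ are $n$-extremal for $n=3,4,6$ respectively. We
call them, with either numbering of the two sides, the {\it classical} graphs.

By passing to dense open subsets we may always suppose that each $X_i$ is smooth
and each projection $Z\to X_i$ is flat and surjective. The walks of length $m$
and type $i$ then form an algebraic set $W^i_m$ of pure dimension
$\dim X_i+d_i+\dots+d_{i+m-1}$. In it the set $D_j$ given by $v_{j-1}=v_{j+1}$
has codimension $d_{i+j}$. Under conditions 1 and 2 the map
$$\pi:W^i_{n-1}\to X_i\times X_{i+n-1}$$
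taking a walk to its ends is injective on the dense open set of reduced walks.
This gives the {\it Moore bound}
\begin{equation}\label{moore}
\dim X_{i+n-1}\ge d_i+d_{i+1}+\dots+d_{i+n-2},
\end{equation}
and condition 3 asks for equality. We shall need van der Waerden's purity theorem
in the following form.

\begin{stat}{Lemma}\label{purity}
Let $\pi:W\to V$ be a dominant, generically injective morphism of varieties, with
$V$ smooth. If the fibre through $w\in W$ has more than one point, then $w$ lies
on a prime divisor which is contracted, that is, whose image has codimension at
least $2$. In particular $w$ lies on a curve contained in its fibre.
\end{stat}

\pf Take generators of the coordinate ring of an affine neighbourhood of $w$.
They are rational functions on $V$. If all of them are regular at $\pi(w)$, they
define a section $s$ of $\pi$ over a neighbourhood $V'$ of $\pi(w)$. Then $s\pi$
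is the identity on a dense subset of $\pi^{-1}(V')$, hence on all of it, and the
fibre is a single point. So a $p$-power of some generator equals $\alpha/\beta$,
with $\alpha,\beta$ coprime in the factorial local ring of $\pi(w)$ and $\beta$
not a unit. A component through $w$ of the zero set of $\beta\pi$ is a prime
divisor, and near $w$ it is mapped into the set $\alpha=\beta=0$.\B

From here to the end of \S4 the graph $\Gamma$ is $n$-extremal.

\begin{stat}{Proposition}\label{curves}
We have $d_0=d_1=1$, and the general $Z_v$ is irreducible.
\end{stat}

\pf By condition 3 every component of $W^i_{n-1}$ dominates
$X_i\times X_{i+n-1}$, so by condition 2 there is only one. Its image
$W^i_2=Z\times_{X_{i+1}}Z$ is then irreducible, whence the generic fibre of
$Z\to X_{i+1}$ is geometrically irreducible. Shrinking again, we make all $Z_v$
irreducible. Then so are all $W^i_m$ and all $D_j$.

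Take a general point of $D_1\subset W^i_{n-1}$. It lies on no other $D_j$, and
its fibre under $\pi$ is infinite, because $v_1$ may be changed. By Lemma
\ref{purity} it lies on a contracted prime divisor. This divisor contains no
reduced walk, so it is contained in some $D_j$, necessarily in $D_1$. Hence the
codimension $d_{i+1}$ of $D_1$ is $1$.\B

\begin{stat}{Proposition}\label{rational}
For generic $v$ the curve $Z_v$ is rational, and each $X_i$ is birationally
equivalent to $\ka^{n-1}$.
\end{stat}

\pf We use a theorem of Abhyankar \cite{Abh}. Let a valuation of the fraction
field of a two-dimensional regular local ring dominate that ring, and let its
residue field be transcendental over the residue field $\kappa$ of the ring. Then
its residue field is $\kappa'(t)$ with $\kappa'$ finite over $\kappa$.

The set $\pi(D_1)$ consists of the ends of the walks of length $n-3$. It has
codimension $2$, and the generic fibre of $D_1\to\pi(D_1)$ is $Z_{v_0}$. Apply
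the theorem to the local ring of $\overline{\pi(D_1)}$ and to a discrete
valuation centred at $D_1$. We see that $Z_{v_0}$ is dominated by a rational
curve, so it is rational.

The walks of length $n-1$ from a fixed generic vertex form a variety birationally
equivalent to $X_{i+n-1}$. It is a tower of families of rational curves. Each
family after the first has the section $v_{j+1}=v_{j-1}$, which generically
passes through a smooth point. So the tower is rational.\B

Let $B_r(x)$ be the closure of the set of ends of the walks of length $r$ from
$x$. The next lemma uses only condition 2 and the facts that the $Z_v$ are
irreducible curves and that the walks of given length from a vertex form an
irreducible set.

\begin{stat}{Lemma}\label{balls}
If $B_{n-2}(x)=B_{n-2}(x')$, then $x=x'$.
\end{stat}

\pf Let $B_r(x)=B_r(x')$ with $1\le r\le n-2$, and work over $\ka_0(x,x')$. Let
$u$ be the end of a generic walk of length $r-1$ from $x'$, and let $y\ne y'$ be
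generic neighbours of $u$. Both are generic in $B_r(x)$, so they are ends of
reduced walks of length $r$ from $x$. Prolong these walks to $u$. By condition 2
one of them is then not reduced, which means that $u\in B_{r-1}(x)$. By symmetry
$B_{r-1}(x)=B_{r-1}(x')$, and we descend to $r=0$.\B

\paragraph{\S2.} In view of \S1 we take $X_0$ and $X_1$ to be open subsets of
copies of $A=\ka^{n-1}$, the projections $Z\to X_i$ being flat and surjective
with irreducible fibres. A generic pair in $X_i\times X_{i+n-1}$ is joined by
exactly one walk of length $n-1$, and this walk is generic. Conversely, the ends
of a generic walk of length at least $n-1$ form a generic pair.

The ends of the walks of type $i$ and length $n-2$ are dense in an irreducible
hypersurface $H_i\subset A\times A$. Let $h_i(x,y)$ be an irreducible equation of
$H_i$, where $x\in X_i$ and $y\in X_{i+n}$. For generic $x$ the zero set of
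$h_i(x,\cdot)$ in $X_{i+n}$ is $B_{n-2}(x)$. Since walks can be reversed, the
following lemma holds in the second variable too.

\begin{stat}{Lemma}\label{pencil}
Let $w\in X_{i+1}$ be generic.
\begin{itemize}
\item[$a)$] If $y$ is generic over $\ka_0(w)$, the only zero of $h_i(\cdot,y)$ on
$Z_w$ is the vertex following $w$ on the walk of length $n-1$ from $w$ to $y$.
\item[$b)$] The functions $h_i(\cdot,y)$ on $Z_w$, for $y\in A$, span a vector
space $P_w$ of dimension $2$. The quotient of two independent members of $P_w$ is
a birational equivalence $Z_w\to\mathbb P^1$.
\end{itemize}
\end{stat}

\pf The triples $(w,x,y)$ with $x$ adjacent to $w$ and $(x,y)\in H_i$ form a
variety of dimension $2n-2$. Those which come from walks $w,x,\dots,y$ of length
$n-1$ are dense in it. A triple with $(w,y)$ generic is a generic point of this
variety, so it comes from such a walk. This proves $a)$.

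Let $L$ be the algebraic closure of $\ka_0(w)$, and let $\xi:Z_w\to\mathbb P^1$
be a birational equivalence defined over $L$. The value of $\xi$ at the zero
found in $a)$ is a non-constant rational function $\eta(y)$ defined over $L$. All
other zeros and poles of $h_i(\cdot,y)$, as a function of $\xi$, lie in a fixed
finite subset of $\mathbb P^1(L)$. Therefore
\begin{equation}\label{monomial}
h_i(x,y)=f(x)\,g(y)\,\big(\xi(x)-\eta(y)\big)^\mu\qquad(x\in Z_w),
\end{equation}
with $f$ and $g$ defined over $L$ and $0<\mu\in\Zp$.

Fix $x$ generic on $Z_w$ over $L$. The polynomial $h_i(x,\cdot)$ is irreducible
over the ordinary function field generated by $x$, so its factors over $\ka$ have
$p$-power multiplicities. As $\xi(x)\notin L$, the function $\xi(x)-\eta$
vanishes along some prime divisor of $A$ which is not defined over $L$. Along
this divisor $g$ has order $0$. Comparing orders in (\ref{monomial}), we see that
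$\mu$ is a unit of $\Zp$. Thus $(\xi-\eta)^\mu=\xi^\mu-\eta^\mu$, and $P_w$ has
the basis $f,f\xi^\mu$.\B

\begin{stat}{Lemma}\label{rank}
Let each of $w\in X_{i+1}$ and $z\in X_{i+n+1}$ be generic. Assume that
$\ka_0(w,z)$ has transcendence degree at least $2n-3$ and that
$(w,z)\notin H_{i+1}$. Then the restriction of $h_i$ to $Z_w\times Z_z$ is not of
the form $\alpha(x)\beta(y)$.
\end{stat}

\pf Let $x\in Z_w$ be generic over $\ka_0(w,z)$. We claim that $(x,z)$ is a
generic pair. The edge $(x,w)$ has transcendence degree at least $n-1$ over
$\ka_0(z)$. If the claim fails, this degree is exactly $n-1$, and the loci of $w$
and $x$ over the algebraic closure of $\ka_0(z)$ are prime divisors
$Y\subset X_{i+1}$ and $Y'\subset X_i$. Their inverse images in $Z$ are
irreducible of dimension $n-1$ with the common generic point $(x,w)$, so they
coincide. Hence no walk from $w$ leaves $Y\cup Y'$. This is impossible, as the
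ends of the walks of length $n-1$ from $w$ are dense in $X_{i+n}$.

Suppose now that $h_i=\alpha\beta$ on $Z_w\times Z_z$. Let $x,\dots,y,z$ be the
walk of length $n-1$ from $x$ to $z$. By Lemma \ref{pencil} the vertex $y$ is the
only zero of $\beta$, so it does not depend on $x$. Two choices of $x$ give two
different walks $w,x,\dots,y$ of length $n-1$. One of them is not reduced, and it
can turn back only at $x$. So its third vertex is $w$, and $w$ is joined to $z$
by a walk of length $n-2$. This contradicts $(w,z)\notin H_{i+1}$.\B

For two walks $x,w,x'$ and $y,z,y'$ of types $i$ and $i+n$ consider
$$\Delta=h_i(x,y)h_i(x',y')-h_i(x,y')h_i(x',y).$$
Choose $b_1,b_2\in A(\ka_0)$ such that the $h_i(\cdot,b_r)$ form a basis of $P_w$
for generic $w$, and put
$$\sigma(x,w,x')=h_i(x,b_1)h_i(x',b_2)-h_i(x,b_2)h_i(x',b_1).$$
Define $\sigma'(y,z,y')$ likewise from a basis of $P_z$. Neither function
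vanishes at a generic walk.

If each of $w$ and $z$ is generic, the restriction of $h_i$ to $Z_w\times Z_z$
belongs to $P_w\otimes P_z$. Hence $\Delta=\sigma\sigma'E$, where $E$ is the
determinant of its matrix in the chosen bases. So $E=\Delta/\sigma\sigma'$ is a
rational function of $(w,z)$ alone, defined over $\ka_0$, and $E\neq0$ by Lemma
\ref{rank}.

Let $Y\ne H_{i+1}$ be a prime divisor of $A\times A$, defined over $\ka_0$, which
dominates both factors. Choose generic walks over the generic point $(w,z)$ of
$Y$. There $\sigma$ and $\sigma'$ do not vanish, nor does $\Delta$, by Lemma
\ref{rank}. Thus $E$ has order $0$ along $Y$. A prime divisor which does not
dominate both factors has an equation in $w$ alone or in $z$ alone. It follows
that $E=E_1(w)E_2(z)h_{i+1}(w,z)^{a_i}$. Writing $\tau_i=\sigma E_1$ and
$\tau_i'=\sigma'E_2$, we have proved

\begin{stat}{Proposition}\label{identity}
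There are exponents $a_0,a_1\in\Zp$ such that
\begin{equation}\label{exchange}
\begin{split}
h_i(x,y)h_i(x',y')&-h_i(x,y')h_i(x',y)\\
&=\tau_i(x,w,x')\,\tau'_i(y,z,y')\,h_{i+1}(w,z)^{a_i}
\end{split}
\end{equation}
whenever each of the walks $x,w,x'$ and $y,z,y'$ is generic and
$h_{i+1}(w,z)\ne0$.\hfill$\Box$
\end{stat}

\paragraph{\S3.} We next apply (\ref{exchange}) along a single walk. Let $W$ be
the variety of walks $v_{-n},\dots,v_n$ with $v_j\in X_j$. Let $\nu$ be a
discrete valuation centred at the prime divisor $D$ given by $v_{-1}=v_1$, and
extend it to $p$-th roots. For $0\le j\le n$ put
$$\theta_j=h_j(v_{-j},v_{n-j}),\qquad m_j=\nu(\theta_j).$$
The functions $\theta_j$ are not zero, because the ends of a generic walk of
length $n$ form a generic pair.

At the generic point of $D$ both halves $v_{-n},\dots,v_0$ and $v_0,\dots,v_n$
are generic walks, so $m_0=m_n=0$. For $0<j<n$ the walk from $v_{-j}$ to
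$v_{n-j}$ can be shortened on $D$ to length $n-2$, so $m_j>0$.

For such $j$ take $w=v_{-j}$ and $z=v_{n-j}$ in (\ref{exchange}), together with
their neighbours on the walk. The vertices $x'=v_{-j+1}$ and $y=v_{n-j-1}$ are
$n-2$ steps apart, so the second product on the left vanishes. We get
$$\theta_{j+1}\theta_{j-1}=\tau_{j+1}\tau'_{j+1}\,\theta_j^{\,a_{j+1}}.$$
Each of the factors $\tau_{j+1},\tau'_{j+1}$ involves only one half of the walk,
and hence is a unit for $\nu$. So the exponents satisfy the linear relations
\begin{equation}\label{linear}
m_{j-1}+m_{j+1}=a_{j+1}m_j\qquad(0<j<n).
\end{equation}
The cases $j=1,2$ show that $a_0,a_1>0$. With $m'_j=\sqrt{a_{j+1}}\,m_j$ the
relations read $m'_{j-1}+m'_{j+1}=\sqrt{a_0a_1}\,m'_j$. Multiply by
$\sin(\pi j/n)$ and sum over $j$. As $\sum_j m'_j\sin(\pi j/n)>0$, we obtain
$\sqrt{a_0a_1}=2\cos(\pi/n)$. In particular $\cos(2\pi/n)$ is rational, and we
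conclude

\begin{stat}{Proposition}\label{feit}
The pair $(n,a_0a_1)$ is one of $(3,1)$, $(4,2)$, $(6,3)$.\hfill$\Box$
\end{stat}

\begin{rem}\label{normal}
Let $q$ be an integral power of $p$. Replacing $h_1$ by $h_1^q$ preserves Lemma
\ref{pencil} and the shape of (\ref{exchange}), and turns $(a_0,a_1)$ into
$(a_0/q,qa_1)$. By Proposition \ref{feit} one of the $a_i$ is a unit of $\Zp$.
So, after interchanging $X_0$ and $X_1$ if necessary, we may assume that $a_0=1$
and $a_1=4\cos^2(\pi/n)$.
\end{rem}

\paragraph{\S4.} It remains to recover the graph from its exponents. Take
independent generic walks $x_{-1},x_0,\dots,x_n$ and $y_{-1},y_0,\dots,y_n$ with
$x_j\in X_j$ and $y_j\in X_{j+n}$. Let $L$ be the algebraic closure of
$\ka_0(x_{-1},x_0,y_{-1},y_0)$. For $\epsilon\in\{-1,0\}$ put
$$\hat h_\epsilon(x,y)=
\frac{h_\epsilon(x,y)\,h_\epsilon(x_\epsilon,y_\epsilon)}
     {h_\epsilon(x,y_\epsilon)\,h_\epsilon(x_\epsilon,y)}.$$
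We have only multiplied $h_\epsilon$ by a function of $x$ and a function of $y$.
So (\ref{exchange}) holds for the $\hat h_i$, with correspondingly modified
factors $\hat\tau_i$ and $\hat\tau'_i$. For $0\le j,l<n$ set
$$t_j=\hat\tau_{j+1}(x_{j-1},x_j,x_{j+1}),\qquad
  s_l=\hat\tau'_{l+1}(y_{l-1},y_l,y_{l+1}).$$

As a function of $x'=x_{j+1}$, the element $t_j$ is a non-zero constant multiple
of $\sigma(x_{j-1},x_j,x')/h_\epsilon(x',y_\epsilon)$, where
$\epsilon\equiv j+1$. Numerator and denominator are non-zero members of
$P_{x_j}$, and only the former vanishes at $x_{j-1}$. By Lemma \ref{pencil},
$t_j$ is therefore a birational coordinate on $Z_{x_j}$. The same holds for $s_l$.
Hence $t=(t_0,\dots,t_{n-1})$ and $s=(s_0,\dots,s_{n-1})$ are together
algebraically independent over $L$, and
$$L(t)=L(x_1,\dots,x_n),\qquad L(s)=L(y_1,\dots,y_n).$$

For $j\equiv l$ modulo $2$ let $K_{j,l}=\hat h_j(x_j,y_l)$. These elements are
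not zero. They equal $1$ when $j\le0$ or $l\le0$, and by (\ref{exchange})
\begin{equation}\label{toda}
K_{j-1,l-1}K_{j+1,l+1}=K_{j-1,l+1}K_{j+1,l-1}+t_js_lK_{j,l}^{\,a_{j+1}}.
\end{equation}
By induction $K_{j,l}=\Phi_{j,l}(t,s)$, where the rational functions $\Phi_{j,l}$
have coefficients in the prime field and {\it depend only on $a_0$ and $a_1$}.

Let $j=n-1$ or $j=n$. Then $x_j$ and $y_j$ are independent and generic over $L$,
and $y_j$ is a rational function of $s$ over $L$. Let $S$ be a tuple of
indeterminates. An automorphism $\gamma$ of $\ka$ over $L$ fixes the rational
function $\Phi_{j,j}(t,S)$ precisely if
$\hat h_j(\gamma x_j,\cdot)=\hat h_j(x_j,\cdot)$. In that case
$h_j(\gamma x_j,\cdot)$ and $h_j(x_j,\cdot)$ are proportional, and Lemma
\ref{balls} gives $\gamma x_j=x_j$. Thus $x_j$ and $\Phi_{j,j}(t,S)$ are fixed by
the same automorphisms.

Now let $\Gamma'$ be a second $n$-extremal graph with the same exponents. Make
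the same construction in $\Gamma'$, choosing its two initial edges independently
and adjoining them to $L$. Since the parameters are algebraically independent, we
may take the walk $x'_{-1},\dots,x'_n$ to have the same parameters $t$. Then
$x_j$ and $x'_j$ are fixed by the same automorphisms over $L$, so
$L(x_j)=L(x'_j)$ for $j=n-1,n$. The edges $(x_{n-1},x_n)$ and $(x'_{n-1},x'_n)$
are generic over $L$. This proves

\begin{stat}{Proposition}\label{unique}
Two $n$-extremal graphs with the same exponents $a_0,a_1$ are birationally
equivalent.\hfill$\Box$
\end{stat}

\paragraph{\S5.} Remark \ref{normal} applies both to a given $n$-extremal graph
and to the classical one. So Propositions \ref{feit} and \ref{unique} yield the
classification.

\begin{stat}{Main Theorem}\label{main}
Let $\Gamma$ be an $n$-extremal algebraic graph over an algebraically closed
field $\ka$, with $n\ge3$. Then, up to interchanging $X_0$ and $X_1$, it is
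birationally equivalent to the incidence graph of
\begin{itemize}
\item the projective plane over $\ka$, and $n=3$; or
\item the symplectic quadrangle over $\ka$, and $n=4$; or
\item the split Cayley hexagon over $\ka$, and $n=6$.\hfill$\Box$
\end{itemize}
\end{stat}

In two situations the equivalence extends to an isomorphism of graphs. The first
is that of generalized polygons.

\begin{stat}{Theorem}\label{polygons}
Let the points, lines and flags of a generalized $n$-gon, $n\ge3$, form
constructible sets $X_0,X_1,Z$ over $\ka$, and let every vertex have infinitely
many neighbours. Then $n\in\{3,4,6\}$ and, after removing subsets of smaller
dimension, the incidence graph is birationally equivalent to a classical one. If
$X_0$ and $X_1$ are complete varieties and $Z$ is closed, it is isomorphic to a
classical one.
\end{stat}

\pf Any two sets $Z_v$ with $v\in X_i$ are related by a projectivity, and the
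projectivities of $Z_v$ act transitively on it \cite[Section 1.5]{VM}.
Projectivities are constructible bijections, so these sets have a common
dimension $d_i>0$. A vertex of $X_i$ has distance at most $n-1$ from every vertex
of $X_{i+n-1}$, which gives condition 3. Hence every component of $Z$ of maximal
dimension yields an $n$-extremal graph.

There is just one such component. Two of them cannot dominate the same component
of $X_i$. Otherwise we could make the first two steps of a walk in either of them
and the remaining steps in the first, and so join a generic pair by two reduced
walks of length $n-1$. On the other hand, independent generic vertices of any two
components of maximal dimension of $X_i$ and $X_{i+n-1}$ are joined by a walk of
length $n-1$. For reasons of dimension each edge of this walk is generic in a
component of maximal dimension, so all its edges lie in the same one. The first
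assertion now follows from the Main Theorem.

Let the $X_i$ be complete and $Z$ closed. Projectivities then have closed graphs,
so they are homeomorphisms and preserve the number of branches at a point. Hence
all $Z_v$ are irreducible unibranch curves, and $Z$ and the spaces of walks are
irreducible. Let $\phi$ be the equivalence with the classical graph
$(X_0',X_1',Z')$, and let $R_i\subset X_i\times X'_i$ be the closure of its
graph. For generic $z\in X_{i+n-1}$, the map $\phi$ induces a bijection
$\phi_z:Z_z\to Z'_{\phi z}$ with closed graph.

Consider the following condition on a pair $(v,v')$: for some $u\in Z_z$, the
distances from $v$ to $u$ and from $v'$ to $\phi_zu$ are at most $n-2$. It is
closed and holds at the generic point of $R_i$, hence on all of $R_i$. If $z$ is
generic over $\ka_0(v,v')$, then $u$ is determined by each of $v$ and $v'$.
Moreover $u$ and $\phi_zu$ are generic in $B_{n-2}(v)$ and $B_{n-2}(v')$. By
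Lemma \ref{balls}, $v$ and $v'$ determine each other. So $R_i$ is the graph of a
bijection $X_i\to X_i'$. The product of these two bijections is a homeomorphism,
and it takes $Z$ onto $Z'$ because both are closed and irreducible.\B

\begin{rem}
For constructible polygons the birational conclusion cannot be improved. The
slanted symplectic quadrangles of \cite{GJS}, obtained by Payne's derivation, are
constructible and not classical.
\end{rem}

The second situation is that of \cite{KL}. For polynomials $f$ and $g$ let
$\Gamma(f,g)$ have two copies of $\ka^3$ as its vertex sets, $x$ being adjacent
to $y$ when
$$x_2+y_2=f(x_1,y_1),\qquad x_3+y_3=g(x_1,y_1,x_2,y_2).$$
It is well known that $\Gamma(x_1y_1,x_1y_1^2)$ has girth eight.

\begin{stat}{Theorem}\label{eight}
Over an algebraically closed field, every graph $\Gamma(f,g)$ without cycles of
length $4$ and $6$ is isomorphic to $\Gamma(x_1y_1,x_1y_1^2)$.
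\end{stat}

\pf The graph is $4$-extremal, and $Z\to X_i$ is a trivial bundle of affine
lines. Identify its function fields $F\supset F_0,F_1$ with those of the
classical graph $\Gamma'=(X_0',X_1',Z')$. The varieties $X_i'$ are $\mathbb P^3$
and a smooth quadric, so all their prime divisors are ample.

The inverse image in $Z'$ of a prime divisor of $X'_0$ dominates $X_1'$, by
ampleness. The same is true in $\Gamma(f,g)$. Otherwise an equation of the
divisor would be constant on the affine lines $Z_w$, hence along all walks, hence
on $X_0$. Now the valuations of $F$ over $F_1$ are the closed points of the
generic fibre of $Z'\to X_1'$, and all but one of them lie on the generic fibre
of $Z\to X_1$. Restrict them to $F_0$. We find that the prime divisors of $X_0$
and of $X_0'$ give the same valuations, except for at most one prime divisor
$C_0\subset X'_0$. The exception does occur, because $X_0$ carries non-constant
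functions.

Thus the smooth affine varieties $X_0$ and $X_0'\setminus C_0$ have the same
regular functions. Define $C_1\subset X_1'$ likewise. As the edge sets are closed
and irreducible, $\Gamma(f,g)$ is isomorphic to $\Gamma'$ with $C=C_0\cup C_1$
removed.

The inverse image of $C_i$ in $Z'$ is irreducible, proper over $X'_{i+1}$ and
generically bijective onto it. By Zariski's theorem its fibres are connected. So
{\it every vertex of $\Gamma'$ has one or all of its neighbours in $C$}. In the
second case the vertex itself lies in $C$, since $\Gamma(f,g)$ has no isolated
vertices.

Call the elements of $X_0'$ points and those of $X_1'$ lines, and call a line
{\it full} if all its points are in $C_0$. A line with two points in $C_0$ is
full. Take a curve in $C_0$ and a point of $C_0$ off it. The lines meeting the
curve form an ample divisor, so one of them passes through the point, and this
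line is full. Every point of $C_0$ is collinear with a point of this line. Hence
$C_0$ is a union of full lines.

Suppose that two full lines are disjoint. Their transversals are full and
pairwise disjoint, so every full line is disjoint from some other. Then every
point of $C_0$ is on two full lines, and so has all its lines in $C_1$. As every
line meets $C_0$, we get $C_1=X_1'$, which is absurd.

So the full lines meet pairwise. There being no triangles, they all pass through
one point $c$, and $C_0=B_2(c)$. Dually $C_1=B_2(M)$ for a line $M$. All lines
through $c$ are full, so they meet $M$, whence $c$ is on $M$. The automorphism
group of $\Gamma'$ is transitive on flags. Therefore all graphs $\Gamma(f,g)$
without cycles of length $4$ and $6$ are isomorphic.\B

We finish with the consequences for dense graphs without short cycles.

\begin{stat}{Theorem}\label{girth}
Let $\ell\ge2$. Let a graph have a constructible vertex set of dimension $d>0$, a
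constructible edge set of dimension $e$, and no cycle of length at most $2\ell$.
Then $e\le(1+1/\ell)d$, and equality is possible only if $\ell\in\{2,3,5\}$ and
$d=\ell$.
\end{stat}

\pf Let $e\ge(1+1/\ell)d$. Take a variety $Z$ of dimension $e$ consisting of
oriented edges, and let $X_0,X_1$ be disjoint copies of the closures of its
projections. This algebraic graph satisfies condition 2 with $n=\ell+1$, and
$d_i\ge e-d\ge d/\ell$. Since $\dim X_i\le d$, equality holds in (\ref{moore})
and in all these estimates. So the graph is $n$-extremal, and the Main Theorem
applies.\B

\begin{rem}
Let such a graph be given by fixed polynomial conditions over $\mathbb Z$, or
over a finite field, with an absolutely irreducible vertex set. Suppose that its
rational points contain no cycle of length at most $2\ell$ over all large prime
fields, or over all finite extensions, respectively. Then there is no such cycle
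over the algebraic closure, for a cycle over $\overline{\mathbb Q}$ would reduce
to one modulo infinitely many primes. By the Lang--Weil estimate, if
$\ell\notin\{2,3,5\}$, the finite graphs with $N$ vertices so obtained have only
$O(N^{1+1/\ell-1/(\ell d)})$ edges. Constructions which work only over special
finite fields, or whose degrees grow with the field, are not covered.
\end{rem}

For $\ell=4$ the shorter cycles need not be excluded, provided the neighbourhoods
are irreducible, as they are for triangular systems of equations.

\begin{stat}{Theorem}\label{C8}
If an algebraic graph with $\dim Z>0$ and irreducible general neighbourhoods has
no cycle of length $8$, then $\dim Z<\frac54\max_i\dim X_i$.
\end{stat}

\pf Suppose not, so that $d_i\ge\frac15\dim Z$. All edges considered below are
generic. Call two vertices {\it twins} if their neighbourhoods have the same
closure. There is no $K_{4,4}$, so a generic vertex has finitely many twins.
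Identifying twins changes no dimension and creates no $8$-cycle. So we assume
that there are no twins.

$i)$ {\it No $4$-cycle has two adjacent vertices each of which is transcendental
over the opposite edge.} Otherwise, generic edges being conjugate, we could erect
such a square on any edge. Three of them, chosen successively and independently,
form a ladder whose boundary is an $8$-cycle.

$ii)$ {\it A generic walk of length $r\le4$ is the only generic walk of that
length with its ends.} Let $v_0,v_1,v_2$ and $v_0,v_1',v_2$ be generic, with
$v_1\ne v_1'$. By $i)$, $v_1'$ is algebraic over $\ka_0(v_0,v_1)$. Then the
generic point $v_2$ of $Z_{v_1}$ lies in $Z_{v_1'}$, and $v_1,v_1'$ are twins.
This settles $r=2$.

Next, two generic walks of length $4$ with the same ends cannot have both
$v_1\ne v_1'$ and $v_3\ne v_3'$. Indeed the case $r=2$ would give $v_2\ne v_2'$,
and $i)$ would give $v_1\ne v_3'$ and $v_1'\ne v_3$, so the walks would form an
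$8$-cycle. If $ii)$ failed for $r=3$, both inner vertices would differ.
Replacing first the initial and then the final three edges of a generic walk of
length $4$, each time independently of the remaining vertex, we would obtain the
pair just excluded. So $ii)$ holds for $r=3$, and hence for $r=4$.

By $ii)$ we have $\dim X_i\ge2d_0+2d_1\ge\frac45\dim Z\ge\dim X_i$. So
$d_0=d_1=d$, say, and both maps $\pi:W^i_4\to X_i\times X_i$ are birational.

$iii)$ {\it A reduced walk $v_0,v_1,v_2$ whose locus over $\ka_0$ has codimension
at most $1$ does not lie on a curve of walks with the same ends.} For $d=1$ the
ends would be twins. For $d>1$ the vertex $v_2$ is transcendental over
$\ka_0(v_0,v_1)$, and $i)$ would fail.

By the Main Theorem every dense open subgraph has a cycle of length less than
$10$. So there is such a cycle with generic edges. By Lemma \ref{purity} some
$\pi$ contracts a prime divisor whose generic walk is reduced and has generic
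edges. The ends of this walk are distinct, by $i)$. Some inner vertex is
transcendental over the ends. Not all three are, since otherwise two independent
walks of the fibre would form an $8$-cycle. So a subwalk of length $2$ or $3$ has
fixed ends and moving inner vertices, and by $iii)$ its length is $3$.

Let $v,b_m,c_m,w$, for $m=1,2,3$, be independent conjugates of this subwalk over
its ends, and let $z$ be a generic neighbour of $c_2$. The walks
$$b_1,v,b_2,c_2,z\qquad\hbox{and}\qquad b_1,c_1,w,c_2,z$$
have the same ends. By Lemma \ref{purity} the first lies on an irreducible curve
of walks $b_1,u_1,u_2,u_3,z$. If $u_3$ moves, the general member forms an
$8$-cycle with the second walk. So $u_3=c_2$. If $u_1$ moves, then
$v,b_1,u_1,u_2,c_2,w,c_3,b_3$ is an $8$-cycle. So only $u_2$ moves, and the walk
$v,b_2,c_2$ contradicts $iii)$.\B

\end{document}
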